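\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill $\square$\medskip}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Navier-Stokes equations on the plane: a continuum of steady flows
for generic forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent AMS classification scheme numbers: 35Q30, 76D03, 76D05

\begin{abstract}
We consider the steady Navier-Stokes system on the plane, with the fluid at
rest at infinity and a smooth, compactly supported force of zero mean. For an
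open and dense set of such forces and all small viscosities, we prove that the
problem has a two-parameter continuum of smooth solutions with finite
Dirichlet integral. The parameter is the centre of vorticity, which can be
prescribed, and each solution is asymptotic at infinity to a point vortex. No
symmetry is assumed. In particular, the generic finiteness of steady states,
valid in bounded domains, fails among forces of zero mean on the plane.
\end{abstract}

\section{Introduction}
\label{sec:1}

This paper deals with the steady Navier-Stokes (NS) system on $\bb R^2$,
\begin{equation}
\label{ns}
\left\{\begin{array}{l} (u\cdot\nabla)u=\nu\Delta u-\nabla p+f,\\
\nabla\cdot u=0,\\ u(x)\to0\quad\text{as }|x|\to\infty,\end{array}\right.
\end{equation}
where $\nu>0$ is the viscosity and $f$ is a smooth force with compact support
and
\begin{equation}
\label{mean}
\int_{\bb R^2}\!\rmd x\,f(x)=0 .
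\end{equation}
We write $x^\perp=(-x_2,x_1)$ and
$\nabla^\perp=(-\partial_{x_2},\partial_{x_1})$. If the vorticity
$\omega=\nabla^\perp\cdot u$ decays fast enough, \eqref{ns} is equivalent to
\begin{equation}
\label{vort}
u\cdot\nabla\omega=\nu\Delta\omega+g,\qquad
u=\nabla^\perp\Delta^{-1}\omega,\qquad g:=\nabla^\perp\cdot f .
\end{equation}

In a bounded domain the steady NS problem is well posed in a generic sense: by
a theorem of Foias and Temam \cite{FT}, it has finitely many solutions for an
open and dense set of forces. On the plane, the condition at infinity has been
an obstacle since the work of Leray \cite{L}; see \cite{Ga,G}. Guillod,
Korobkov and Ren \cite{GKR} proved that under \eqref{mean} the problem
\eqref{ns} always has a solution with finite Dirichlet integral. Their method
gives no rate of decay, and it does not say whether the solution is isolated.
Solutions with known decay have been constructed for small forces which are
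symmetric \cite{Y}, or satisfy compatibility conditions \cite{G}, or are close
to a radial force \cite{MT}. Hillairet and Wittwer \cite{HW} discovered, in the
exterior of a disk, that a large circulation improves the decay of the
vorticity; see also \cite{GHM}. This mechanism is used below.

Some forms of non-uniqueness are known. Hamel's explicit solutions \cite{H} and
their perturbations \cite{LP} live in exterior domains and require a flux into
the obstacle. On the plane, Guillod and Wittwer \cite{GW} found infinitely many
weak solutions of the first two equations in \eqref{ns}, but their limits at
infinity are not controlled. Fujii \cite{F} constructed a special small force
in $\dot H^{-2}$ with more than one solution in $L^2$.

We show that at small viscosity non-uniqueness is the rule. For an open and
dense set of forces satisfying \eqref{mean}, the solutions of \eqref{ns}
include a family indexed by the points $a$ of a disk, where $a$ is the centre
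of vorticity,
\begin{equation}
\label{centre}
\int_{\bb R^2}\!\rmd x\,(x-a)\,\omega(x)=0 .
\end{equation}
For a residual set of forces, $a$ can be taken in an open and dense subset of
the plane, however far from the support of $f$, provided $\nu$ is small enough.
Thus the condition at infinity leaves two real parameters undetermined. The
result also provides, for generic large forces, solutions with an explicit far
field. As $\nu\to0$ the fields $\nu u$ converge to circular Euler flows. The
averaging condition of Prandtl and Batchelor \cite{B} fixes the profile of the
limit once its centre is given, but the centre is not selected.

Our approach is suggested by the work of Boldrighini and Butt\`a \cite{BB} on
the flat cylinder. They write the vorticity equation in Fourier modes, and
enforce the no-slip condition, a linear non-local constraint on $\omega$, by an
unknown production of vorticity. Here the constraint is \eqref{centre}, and we
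enforce it by a production term with two unknown coefficients. Once the
modified equation is solved, the balance of momentum and \eqref{mean} force
this term to vanish.

The analytic difficulty is that for a general force the angular velocity of the
circular flow changes sign, so that the linearized problem has critical layers.
We treat them with cut-off multipliers, an Airy-type profile and a limiting
absorption principle. These tools come from the stability theory of shear flows
and vortices \cite{BCV,CWZ,LWZ,WZZ}, and we prove the versions we need.

We do not settle the existence problem for forces of non-zero mean or for flows
past an obstacle. Nor do we claim that the solutions constructed here are the
only ones.

\section{Notation and formulation of the main results}
\label{sec:2}

Fix $R_0>0$, and let $\mc F$ be the Fr\'echet space of smooth forces which
vanish for $|x|\ge R_0$ and satisfy \eqref{mean}. For $f\in\mc F$ the torque
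$M=\int\rmd x\,(x-a)^\perp\cdot f$ does not depend on $a\in\bb R^2$. Given $a$,
we use polar coordinates $(r,\theta)$ centred at $a$, and write $\av{\cdot}$
for the average over $\theta$. The norm of $L^2(\bb R^2)$ is $\|\cdot\|$, and
integrals in $\rmd x$ are over the plane.

The circular flow associated with the pair $(f,a)$ is
\begin{equation}
\label{sigma}
U_a(x)=\sigma(r)\,(x-a)^\perp,\qquad
\sigma(r):=\frac1{4\pi}\int\!\rmd y\,
\frac{(y-a)^\perp\cdot f(y)}{\max\{r,|y-a|\}^2}.
\end{equation}
Its vorticity is $\Omega=2\sigma+r\sigma'$. Differentiating \eqref{sigma} we
get
\begin{equation}
\label{b}
b:=\frac{\Omega'}r=\sigma''+\frac3r\sigma'=-\frac{\av{f_\theta}}r,
\qquad -\Delta\Omega=\av g,
\end{equation}
where $f_\theta$ is the angular component of $f$. The functions
$\sigma,\Omega,b$ are smooth on the plane and depend continuously on $(f,a)$,
with all their derivatives. For $r\ge|a|+R_0$ we have $\sigma=M/(4\pi r^2)$ and
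$\Omega=b=0$.

We call $(f,a)$ \emph{regular} if $M\ne0$, $\sigma(0)\ne0$, and all the zeros
of $\sigma$ are simple. There are then finitely many zeros $r_j$, possibly
none. Regular pairs form an open set, on which the zeros move continuously. For
a regular pair and a radial function $G\in L^1$ with compact support, H\"older
continuous near the $r_j$, we set
\begin{equation}
\label{Lambda}
\Lambda[G]:=\int\!\rmd x\,\frac{G}{\sigma-\rmi0}
=\mathrm{p.v.}\!\int\!\rmd x\,\frac G\sigma
+2\pi^2\rmi\sum_j\frac{r_j\,G(r_j)}{|\sigma'(r_j)|}.
\end{equation}

For $n\ge1$ let $\mc H_n$ be the Hilbert space of functions
$\phi=\phi(r)\rme^{\rmi n\theta}$ with $\nabla\phi\in L^2$. We use the same
letter for a function and its radial profile. In the variable $\log r$ one sees
at once that
\begin{equation}
\label{hardy}
\|\phi/r\|\le n^{-1}\|\nabla\phi\|,\qquad
\sup|\phi|\le n^{-1/2}\|\nabla\phi\| .
\end{equation}
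The steady Rayleigh equation for $U_a$ corresponds to the form
\begin{equation}
\label{Q}
Q_n(\phi,\varphi):=\int\!\rmd x\,\nabla\phi\cdot\nabla\bar\varphi
+\Lambda[b\,\phi\,\bar\varphi],\qquad\phi,\varphi\in\mc H_n .
\end{equation}
We say that $(f,a)$ is \emph{admissible} if it is regular and, for every
$n\ge2$, $Q_n(\phi,\cdot)=0$ implies $\phi=0$. There is no condition on $n=1$.
The following criterion provides examples, and is also the key to genericity.

\begin{lemma}
\label{lem:crit}
A regular pair is admissible if $b(r_j)>0$ at every zero of $\sigma$, and in
particular if $\sigma$ has no zeros.
\end{lemma}
\proof Let $n\ge2$ and $Q_n(\phi,\phi)=0$. Taking the imaginary part we find
$\phi(r_j)=0$ for all $j$. By \eqref{b} the function $V=r\sigma$ satisfies
\begin{equation}
\label{V}
V''+\frac{V'}r-\frac V{r^2}=\frac b\sigma\,V .
\end{equation}
Hence, if $I$ is a component of $\{r>0:\sigma\ne0\}$ and
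$\psi\in C_c^\infty(I)$,
\[
\int_I\!\rmd r\,r\Big[|\psi'|^2+\Big(\frac1{r^2}+\frac b\sigma\Big)|\psi|^2\Big]
=\int_I\!\rmd r\,r\,V^2\Big|\Big(\frac\psi V\Big)'\Big|^2\ge0 .
\]
Since $\phi$ vanishes at the $r_j$, by density and Hardy's inequality the left
side is non-negative also for $\psi=\phi$. Summing over the components we
obtain $0=Q_n(\phi,\phi)\ge(n^2-1)\|\phi/r\|^2$.
\qed

For instance, $(f,a)$ is admissible whenever $(x-a)^\perp\cdot f$ is
non-negative and not identically zero. This applies to the couple
$f=[\chi(x+e_2)-\chi(x-e_2)]e_1$, where $\chi\ge0$ is a bump function supported
in $|x|<\frac12$, for every $a$ in the strip $|a_2|\le\frac12$.

We can now state the main result.

\begin{theorem}
\label{thm:main}
Let $(f_0,a_0)$ be admissible. There are a neighbourhood $\mc U$ of $f_0$ in
$\mc F$, a disk $\mc V$ centred at $a_0$, and constants $\nu_0,C>0$, with the
following property. For all $f\in\mc U$, $a\in\mc V$ and $0<\nu<\nu_0$, the
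problem \eqref{ns} has a smooth solution $u_a$ with $\nabla u_a\in L^2$, whose
vorticity satisfies $(1+|x|)^4\omega_a\in L^2$ and
\begin{equation}
\label{moments}
\int\!\rmd x\,\omega_a=\frac M{2\nu}\ne0,\qquad
\int\!\rmd x\,(x-a)\,\omega_a=0 .
\end{equation}
Moreover,
\begin{equation}
\label{asym}
\big|u_a(x)-\nu^{-1}U_a(x)\big|\le\frac{C\,\nu^{1/4}}{(1+|x-a|)^2}
\qquad\forall\,x\in\bb R^2 .
\end{equation}
For fixed $f$ and $\nu$, the map $a\mapsto u_a-u_{a_0}$ is injective and
continuous from $\mc V$ to $H^1(\bb R^2)$.
\end{theorem}

By \eqref{asym}, $u_a=M x^\perp/(4\pi\nu|x|^2)+O(|x|^{-2})$ at infinity. Hence
all the members of the family have the same leading far field, and any two of
them differ by a field of finite energy. The hypothesis of the theorem is
generic.

\begin{theorem}
\label{thm:gen}
The admissible pairs form an open subset of $\mc F\times\bb R^2$. For each
$a\in\bb R^2$, the forces $f$ such that $(f,a)$ is admissible are dense in
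$\mc F$.
\end{theorem}

\begin{corollary}
\label{cor}
i) For every $f$ in an open and dense subset of $\mc F$ and all
$\nu<\nu_0(f)$, the set of smooth solutions of \eqref{ns} with finite Dirichlet
integral contains a homeomorphic image of a closed disk.

ii) For each $\nu>0$ the same conclusion holds for all $f$ in a non-empty open
subset of $\mc F$.

iii) For every $f$ in a residual subset of $\mc F$ there is an open and dense
set $A_f\subset\bb R^2$ with the following property. If $K\subset A_f$ is
compact and $\nu<\nu_0(f,K)$, then each point of $K$ is the centre of vorticity
of a solution of \eqref{ns}.
\end{corollary}

Section \ref{sec:3} contains the analysis of the equation linearized at $U_a$.
The three statements above are proved in Section \ref{sec:4}.

\section{The linearized problem}
\label{sec:3}

Throughout this section $(f,a)$ ranges over a small neighbourhood of an
admissible pair $(f_0,a_0)$, and $\eps=\nu^2$ is small. The constants $C$ depend
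only on this neighbourhood. We move the origin to $a$, and fix
$R\ge|a|+R_0+2$, the same for all these $a$. The disk $\{r<R\}$ is denoted by
$B_R$, and $\rho:=(1+r^2)^{1/2}$.

Let $Y$ be the space of real functions $h$ with $\av h=0$ and
$\|h\|_Y:=\|\rho^6h\|<\infty$. Let $X$ be the Banach space of real functions
$\zeta$ with $\av\zeta=0$ for which, setting $\phi=\Delta^{-1}\zeta$, the norm
\begin{equation}
\label{X}
\|\zeta\|_X:=\eps^{\frac16}\|\rho^2\nabla\phi\|_\infty
+\eps^{\frac13}\|\rho^4\zeta\|
+\eps^{\frac59}\big\|(\rho/r)^{\frac23}\rho^4\partial_\theta\zeta\big\|
+\eps^{\frac23}\|\rho^5\nabla\zeta\|
\end{equation}
is finite. The linearized operator is
\[
\mc L\zeta:=\sigma\,\partial_\theta\zeta-b\,\partial_\theta\phi
-\eps\Delta\zeta .
\]
To define the production term, we fix a radial function
$\vartheta\in C_c^\infty(B_1)$ with $\vartheta\ge0$, $\vartheta\not\equiv0$.

\begin{theorem}
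\label{thm:lin}
If $\eps$ is small enough, for each $h\in Y$ there is a unique pair
$(\zeta,\lambda)\in X\times\bb R^2$ such that
\begin{equation}
\label{lin}
\mc L\zeta=h+\vartheta\,\lambda\cdot x,\qquad\int\!\rmd x\,x\,\zeta=0 .
\end{equation}
The linear map $\mc R:h\mapsto\zeta$ satisfies
$\|\mc Rh\|_X\le C|\log\eps|^2\,\|h\|_Y$.
\end{theorem}

We solve \eqref{lin} one angular mode at a time, beginning with the inviscid
problem. Set $z=r\rme^{\rmi\theta}$ and $q=\vartheta z$. Let
$\mc K_1=\mc H_1\times\bb C$ and $\mc K_n=\mc H_n\times\{0\}$ for $n\ge2$, with
norm $(\|\nabla\phi\|^2+|c|^2)^{1/2}$. On $\mc K_n$ we consider the form
\begin{equation}
\label{Bn}
\mc B_n\big((\phi,c),(\varphi,\gamma)\big)
:=\int\!\rmd x\,\nabla\phi\cdot\nabla\bar\varphi
+\Lambda\big[(b\phi+cq)\,\overline{(\varphi+\gamma z)}\big],
\end{equation}
which coincides with $Q_n$ if $n\ge2$. We identify bounded forms with operators
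on $\mc K_n$.

\begin{lemma}
\label{lem:inv}
For any regular pair, $\mc B_n$ is the identity plus a compact operator. If the
neighbourhood of $(f_0,a_0)$ is small enough, every $\mc B_n$ is invertible and
$\|\mc B_n^{-1}\|\le C$ for all $n\ge1$.
\end{lemma}
\proof Let $J$ be a union of small closed intervals centred at the zeros of
$\sigma$. If $G$ is supported in $B_R$, then
$|\Lambda[G]|\le C(\|G\|_{C^{1/4}(J)}+\|G\|_{L^1})$. The restriction maps from
$\mc H_n$ to $C^{1/4}(J)$ and to $L^2(B_R)$ are compact, which proves the first
assertion. By \eqref{hardy},
\begin{equation}
\label{prod}
\|\phi\bar\varphi\|_{H^1(J)}+\|\phi\bar\varphi\|_{L^1(B_R)}
\le Cn^{-1/2}\|\nabla\phi\|\,\|\nabla\varphi\| ,
\end{equation}
so that $\|\mc B_n-I\|\le Cn^{-1/2}$. On $J$ we have
$(\sigma-\rmi0)^{-1}=(\sigma')^{-1}\partial_r\log(\sigma-\rmi0)$, and
$\log(\sigma-\rmi0)\in L^2(J)$ depends continuously on $(f,a)$. Hence, by
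\eqref{prod} and an integration by parts, each $\mc B_n$ depends continuously
on $(f,a)$ in operator norm. It is therefore enough to prove that $\mc B_n$ is
injective at $(f_0,a_0)$. For $n\ge2$ this is the definition of admissibility.

Let $(\phi,c)$ be in the kernel of $\mc B_1$. By \eqref{b} we have
$\Delta(\sigma z)=bz$, and $\sigma z\in\mc H_1$. Testing with $(\sigma z,0)$ we
get
\[
0=-\int\!\rmd x\,b\phi\bar z+\int\!\rmd x\,(b\phi+cq)\bar z
=c\int\!\rmd x\,\vartheta r^2,
\]
so $c=0$. Testing with $(\varphi,0)$ gives
$\Delta\phi=b\phi/(\sigma-\rmi0)$. This distribution has compact support, so
$\phi$ is a multiple of $z/r^2$ for large $r$, the coefficient being
proportional to the pairing of $\Delta\phi$ with $\bar z$. Testing with $(0,1)$
shows that the pairing is zero. Thus $\phi=0$ for large $r$.

Between the zeros of $\sigma$ the profile $\phi$ solves the regular ODE
\eqref{V}. Therefore it vanishes to the right of the last zero, or everywhere
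if there are no zeros. Suppose that $\phi=0$ for $r\ge r_j$. By Hardy's
inequality $\Delta\phi=b\phi/\sigma$ is square integrable near $r_j$, so $\phi$
is $C^1$ there and $\phi(r_j)=\phi'(r_j)=0$. On the interval adjacent to $r_j$
on the left, the Wronskian $r(V\phi'-V'\phi)$ is constant, hence zero. So
$\phi$ is a multiple of $V$ on this interval, and it vanishes because
$V'(r_j)\ne0$. By induction $\phi=0$.
\qed

We turn to the viscous problem. For the mode $n\ge1$ set
\[
\delta:=(\eps/n)^{1/3},\qquad\ell:=\log(1/\delta),\qquad
d(r):=\min\{1,\min_j|r-r_j|\},
\]
with $d=1$ if $\sigma$ has no zeros. Here $\delta\le\eps^{1/3}$ is the width of
the critical layers, and $C^{-1}d\le\rho^2|\sigma|\le Cd$. We use the norm
\[
[w]:=\big\|(d+\delta)^{1/2}\rho^4w\big\|+\delta^{3/2}\|\rho^5\nabla w\| .
\]
As the integral of $(d+\delta)^{-1}$ over $B_R$ is at most $C\ell$, the
Cauchy-Schwarz inequality gives
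\begin{equation}
\label{L1}
\int\!\rmd x\,\rho\,|w|\le C\ell^{1/2}[w] .
\end{equation}

\begin{lemma}
\label{lem:ad}
Let $h$ be a function of mode $n$ with $\rho^6h\in L^2$. Let $G\in L^2$ be a
vector field supported in $B_R$ whose divergence is of mode $n$. The equation
\begin{equation}
\label{ad}
\rmi\sigma w-\delta^3\Delta w=h+\delta^3\,\nabla\cdot G
\end{equation}
has a unique solution $w\in\mc H_n$, and for small $\eps$
\begin{equation}
\label{adest}
[w]\le C\mc N,\qquad
\mc N:=\big\|(d+\delta)^{-1/2}\rho^6h\big\|+\delta^{3/2}\|G\| .
\end{equation}
\end{lemma}
\proof Existence and uniqueness follow from the Lax-Milgram lemma and
\eqref{hardy}. For $N>2R$ let $m=\min\{\rho,N\}^5$, so that
$|\nabla m|\le5m/\rho$. The quantities
\[
D=\|m\nabla w\|,\qquad W=\|mw/\rho\|,\qquad
S=\|(d+\delta)^{1/2}mw/\rho\|
\]
are finite, and $\delta^{1/2}W\le S$. We test \eqref{ad} with $\chi m^2\bar w$,
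where $\chi$ is real and radial, $|\chi|\le1$, and
$|\nabla\chi|\le\delta^{-1}1_{B_R}$. The contribution of the right side is at
most
\[
\mc NS+C\delta^3\|G\|(D+\delta^{-1}W)\le CP,\qquad
P:=\mc N\,(S+\delta^{3/2}D).
\]
With $\chi=1$, the real part gives $\delta^3D^2\le CP+C\delta^3DW$, whence
\begin{equation}
\label{re}
\delta^3D^2\le CP+C\delta^2S^2 .
\end{equation}
With $\chi=\mathrm{sign}(\sigma)\min\{1,d/\delta\}$, the imaginary part gives
\[
\int_{d\ge\delta}\!\rmd x\,d\,\frac{m^2|w|^2}{\rho^2}
\le CP+C\delta^2DW\le CP+C\delta^{3/2}DS .
\]
Inside the layers we use the one-dimensional inequality
\[
\delta\int_{d<\delta}\!\rmd x\,|w|^2
\le C\delta\int_{\delta<d<2\delta}\!\rmd x\,|w|^2+C\delta^3D^2 .
\]
The last two estimates imply $S^2\le CP+C\delta^3D^2$. Combining this with
\eqref{re}, for small $\delta$ we get $S^2+\delta^3D^2\le CP$, that is,
$S+\delta^{3/2}D\le C\mc N$. We conclude by letting $N\to\infty$.
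\qed

We denote by $Th$ the solution of \eqref{ad} with $G=0$. By \eqref{adest} and
\eqref{hardy},
\begin{equation}
\label{T}
[Th]\le C\delta^{-1/2}\|\rho^6h\|,\qquad
[Tk]\le C\ell^{1/2}\|\nabla k\| ,
\end{equation}
where $k$ is any element of $\mc H_n$ supported in $B_R$. The next lemma is a
limiting absorption principle, uniform in $n$.

\begin{lemma}
\label{lem:lap}
Let $k\in\mc H_n$ be supported in $B_R$, let $(\varphi,\gamma)\in\mc K_n$, and
set $\psi=\varphi+\gamma z$. Then
\[
\Big|\int\!\rmd x\,\rmi\,(Tk)\,\bar\psi-\Lambda[k\bar\psi]\Big|
\le C(\delta\ell)^{1/2}\,\|\nabla k\|\,\big(\|\nabla\varphi\|+|\gamma|\big).
\]
\end{lemma}
\proof The function
\[
A(y):=\int_0^\infty\!\rmd t\,\rme^{-\rmi yt-t^3/3},\qquad y\in\bb R,
\]
satisfies $\rmi yA-A''=1$. Integrating by parts, we have
$|A^{(i)}(y)|\le C(1+|y|)^{-1-i}$ for $i\le2$. The function
$\beta=|\nabla\sigma|^2+\sigma^2$ is smooth and bounded below on $B_R$. On this
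disk we set
\[
\kappa:=\delta\beta^{1/3},\qquad E:=\kappa^{-1}A(\sigma/\kappa).
\]
As $|\nabla\kappa|+|\nabla^2\kappa|\le C\kappa$, we find
\[
|E|\le\frac C{d+\delta},\qquad|\nabla E|\le\frac C{(d+\delta)^2},\qquad
\Delta E=\frac{|\nabla\sigma|^2}{\kappa^3}A''\Big(\frac\sigma\kappa\Big)
+O\Big(\frac1{(d+\delta)^2}\Big).
\]
Since $\rmi\sigma E-1=A''(\sigma/\kappa)$, it follows that
\[
\rmi\sigma E-\delta^3\Delta E-1
=\frac{\sigma^2}\beta A''\Big(\frac\sigma\kappa\Big)
+O\Big(\frac{\delta^3}{(d+\delta)^2}\Big)
=O\Big(\frac{\delta^3}{(d+\delta)^2}\Big).
\]
The remainder $e=Tk-Ek$ solves \eqref{ad} with
\[
h=k\,(1-\rmi\sigma E+\delta^3\Delta E)+\delta^3\nabla E\cdot\nabla k,
\qquad G=E\nabla k .
\]
For these data $\mc N\le C\delta^{1/2}\|\nabla k\|$. Moreover
$|\psi|\le(\|\nabla\varphi\|+|\gamma|)\rho$. By Lemma \ref{lem:ad} and
\eqref{L1}, the integral of $e\bar\psi$ obeys the required bound.

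It remains to compare $\int\rmd x\,\rmi Ek\bar\psi$ with $\Lambda[k\bar\psi]$.
The norms of $k\bar\psi$ in $C^{1/2}(J)$ and in $L^1$ are at most
$C\|\nabla k\|(\|\nabla\varphi\|+|\gamma|)$. We use a partition of unity. Away
from the zeros of $\sigma$, $|\rmi E-1/\sigma|\le C\delta$. Near a zero we take
$y=\beta^{-1/3}\sigma$ as a coordinate, so that
$E=\beta^{-1/3}\delta^{-1}A(y/\delta)$. The function $A(y)-(1+\rmi y)^{-1}$ is
the Fourier transform of $(\rme^{-t^3/3}-\rme^{-t})1_{t>0}$, which is
continuous and vanishes at $t=0$. It is therefore $O(y^{-2})$ at infinity and
has zero integral. Hence, for $\Psi\in C^{1/2}$ supported in a fixed interval,
\[
\int\!\rmd y\,\frac\rmi\delta A\Big(\frac y\delta\Big)\Psi
=\int\!\rmd y\,\frac{\Psi}{y-\rmi\delta}+O\big(\delta^{\frac12}\|\Psi\|_{C^{1/2}}\big)
=\int\!\rmd y\,\frac{\Psi}{y-\rmi0}+O\big(\delta^{\frac12}\|\Psi\|_{C^{1/2}}\big).
\]
Since $\beta^{-1/3}(y-\rmi0)^{-1}=(\sigma-\rmi0)^{-1}$, the lemma follows.
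\qed

\noindent{\bf Proof of Theorem \ref{thm:lin}.} Write
$h=2\,\mathrm{Re}\sum_{n\ge1}h_n$, where $h_n$ is of mode $n$, and decompose
$\zeta$ and $\phi$ in the same way. Set $H_n=\|\rho^6h_n\|$, and write
$\vartheta\,\lambda\cdot x=2\,\mathrm{Re}(\rmi c_1q)$ and $c_n=0$ for $n\ge2$.
After division by $n$, the $n$-th mode of \eqref{lin} reads
\begin{equation}
\label{mode}
\zeta_n=T\big(\rmi b\phi_n+\rmi c_nq+h_n/n\big),\qquad\Delta\phi_n=\zeta_n,
\end{equation}
with the additional condition $\int\rmd x\,\zeta_1\bar z=0$. Equivalently,
$\zeta_n$ is defined by the first formula in \eqref{mode}, and
$(\phi_n,c_n)\in\mc K_n$ satisfies, for all $(\varphi,\gamma)\in\mc K_n$ and
$\psi=\varphi+\gamma z$,
\begin{equation}
\label{weak}
\int\!\rmd x\,\nabla\phi_n\cdot\nabla\bar\varphi
+\int\!\rmd x\,\rmi\,T(b\phi_n+c_nq)\,\bar\psi
=-\frac1n\int\!\rmd x\,(Th_n)\,\bar\psi .
\end{equation}
By Lemma \ref{lem:lap}, the form on the left differs from $\mc B_n$ by at most
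$C(\delta\ell)^{1/2}$, which tends to zero with $\eps$ uniformly in $n$. By
Lemma \ref{lem:inv}, \eqref{weak} has a unique solution. Using \eqref{L1} and
\eqref{T} we obtain
\begin{equation}
\label{zn}
\|\nabla\phi_n\|+|c_n|\le C\ell^{1/2}\delta^{-1/2}n^{-1}H_n,\qquad
[\zeta_n]\le C\ell\,\delta^{-1/2}n^{-1}H_n .
\end{equation}

To bound the velocity we use the formula
\[
\phi_n(r)=-\frac1{2n}\int_0^\infty\!\rmd t\,t\,
\Big(\frac{\min\{r,t\}}{\max\{r,t\}}\Big)^n\zeta_n(t),
\]
which gives
\[
|\nabla\phi_n|\le\int_0^\infty\!\rmd t\,\min\Big\{1,\frac{t^2}{r^2}\Big\}|\zeta_n(t)|
\le\frac C{\rho^2}\int_0^\infty\!\rmd t\,(1+t^2)\,|\zeta_n(t)| .
\]
By the Cauchy-Schwarz inequality, the part $t>\delta^2$ of the last integral is
at most $C\ell^{1/2}[\zeta_n]$, and the part $t<\delta^2$ is at most
$C\delta^2\|\zeta_n/r\|\le C[\zeta_n]$. As $\delta=(\eps/n)^{1/3}$, we deduce
from \eqref{zn} that
\begin{align*}
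\|\rho^2\nabla\phi_n\|_\infty&\le C\ell^{3/2}\eps^{-1/6}n^{-5/6}H_n,\\
\|\rho^4\zeta_n\|&\le C\ell\,\eps^{-1/3}n^{-2/3}H_n,\\
\|\rho^5\nabla\zeta_n\|&\le C\ell\,\eps^{-2/3}n^{-1/3}H_n .
\end{align*}
By H\"older's inequality we also have
\[
\big\|(\rho/r)^{\frac23}\rho^4\partial_\theta\zeta_n\big\|
\le\big(n\|\rho^4\zeta_n\|\big)^{\frac13}\|\rho^5\nabla\zeta_n\|^{\frac23}
\le C\ell\,\eps^{-5/9}n^{-1/9}H_n .
\]
Finally, $\ell\le C|\log\eps|\log(1+n)$. We sum the first bound over $n$ by the
Cauchy-Schwarz inequality, and the other three by orthogonality. This gives
$\|\zeta\|_X\le C|\log\eps|^2\|h\|_Y$. Uniqueness holds because the modes of
any solution in $X\times\bb R^2$ satisfy \eqref{weak}.
\qed

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:gen} and Corollary \ref{cor}}
\label{sec:4}

We keep the notation of Section \ref{sec:3}, with the origin at $a$. Setting
$u=\nu^{-1}v$ and $\omega=\nu^{-1}w$, equation \eqref{vort} becomes
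$v\cdot\nabla w-\eps\Delta w=\eps g$. We shall solve the equation with
production term,
\begin{equation}
\label{mod}
v\cdot\nabla w-\eps\Delta w=\eps g+\vartheta\,\lambda\cdot x,\qquad
v=\nabla^\perp\Delta^{-1}w,
\end{equation}
in the form $w=\Omega+\xi+\zeta$, with $\xi$ radial and $\zeta\in X$. The first
step is to express $\xi$ in terms of $\zeta$.

\begin{lemma}
\label{lem:mean}
Given $\zeta\in X$, let $\tilde v=\nabla^\perp\Delta^{-1}\zeta$ and
\begin{equation}
\label{s}
s(r):=-\frac1\eps\int_r^\infty\frac{\rmd t}t\,\av{\tilde v_r\tilde v_\theta}(t),
\qquad\xi:=2s+rs' .
\end{equation}
Then $\nabla^\perp\Delta^{-1}\xi=s\,x^\perp$, $\int\rmd x\,\xi=0$, and
$\eps\Delta\xi=\av{\tilde v\cdot\nabla\zeta}$. Moreover,
\begin{equation}
\label{sest}
|s|\le C\eps^{-\frac43}\,\frac{\log(2+1/r)}{\rho^4}\,\|\zeta\|_X^2,\qquad
\|\rho^5\xi\|+\|\rho^6\nabla\xi\|\le C\eps^{-\frac32}\|\zeta\|_X^2 .
\end{equation}
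The corresponding bilinear estimates hold for the polarizations of the
quadratic maps $\zeta\mapsto s$ and $\zeta\mapsto\xi$.
\end{lemma}
\proof The bound on $s$ follows from
$|\tilde v|\le\eps^{-1/6}\rho^{-2}\|\zeta\|_X$. Thus $\xi$ is the curl of
$s\,x^\perp$ and tends to zero at infinity, and its integral over a disk of
radius $r$ is $2\pi r^2s(r)$, which tends to zero as well. Since $\tilde v$ is
solenoidal and has curl $\zeta$, an integration by parts in $\theta$ gives
$\av{\tilde v_r\zeta}=r^{-2}(r^2\av{\tilde v_r\tilde v_\theta})'$. Therefore
\[
\eps\,\xi'=\eps\,r^{-2}(r^3s')'=\av{\tilde v_r\zeta}.
\]
This identity yields the bound on $\nabla\xi$, and the bound on $\xi$ follows
by Hardy's inequality. Taking the divergence of
$\eps\nabla\xi=\av{\tilde v_r\zeta}\,x/r$ we get
$\eps\Delta\xi=\av{\nabla\cdot(\tilde v\zeta)}$. The same computations apply to
the polarized maps.
\qed

\noindent{\bf Proof of Theorem \ref{thm:main}.} With $\xi$ as in Lemma
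\ref{lem:mean}, the velocity is $v=(\sigma+s)x^\perp+\tilde v$. By \eqref{b}
and the lemma, the angular average of \eqref{mod} is satisfied. As
$\tilde v\cdot\nabla\Omega=-b\,\partial_\theta\phi$, the remaining part of
\eqref{mod} is
\begin{gather}
\label{nl}
\mc L\zeta=\eps(g-\av g)-N(\zeta)+\vartheta\,\lambda\cdot x,\\
N(\zeta):=\tilde v\cdot\nabla\zeta-\av{\tilde v\cdot\nabla\zeta}
+s\,\partial_\theta\zeta+\tilde v\cdot\nabla\xi .\nonumber
\end{gather}
By \eqref{X}, \eqref{sest} and the inequality
$\log(2+1/r)\le C(\rho/r)^{2/3}$,
\begin{align*}
\|\rho^6\,\tilde v\cdot\nabla\zeta\|&\le\eps^{-5/6}\|\zeta\|_X^2,\\
\|\rho^6s\,\partial_\theta\zeta\|&\le C\eps^{-17/9}\|\zeta\|_X^3,\\
\|\rho^6\,\tilde v\cdot\nabla\xi\|&\le C\eps^{-5/3}\|\zeta\|_X^3 .
\end{align*}
These are bounds on bilinear and trilinear maps. Hence, on the ball of radius
$\varrho$ in $X$, the map $N:X\to Y$ has Lipschitz constant at most
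$C(\eps^{-5/6}\varrho+\eps^{-17/9}\varrho^2)$. Also $N(0)=0$.

Consider the map $\zeta\mapsto\mc R[\eps(g-\av g)-N(\zeta)]$, and take
$\varrho=C_1\eps|\log\eps|^2$. By Theorem \ref{thm:lin}, for $C_1$ large the
image of zero has norm at most $\varrho/2$. The Lipschitz constant on the ball
is at most
\[
C\big(C_1\eps^{1/6}|\log\eps|^4+C_1^2\eps^{1/9}|\log\eps|^6\big),
\]
which is less than $\frac12$ for small $\eps$. The map is then a contraction of
the ball. Its fixed point gives a solution $(w,\lambda)$ of \eqref{mod} such
that $\rho^4w$ and $\rho^5\nabla w$ are in $L^2$, $v$ is bounded, and
\[
\int\!\rmd x\,w=\int\!\rmd x\,\Omega=\frac M2,\qquad\int\!\rmd x\,x\,w=0 .
\]

We now show that the production term vanishes. Multiply \eqref{mod} by $x_j$
and integrate, which is legitimate by the decay of $w$ and $\nabla w$. The
viscous term gives zero, and $\int\rmd x\,x_jg=0$ by \eqref{mean}. The
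transport term gives $-\int\rmd x\,v_jw$, and
\[
\int\!\rmd x\,v\,w=\frac1{2\pi}\iint\!\rmd x\,\rmd y\,
\frac{(x-y)^\perp}{|x-y|^2}\,w(x)\,w(y)=0
\]
by antisymmetry; the double integral converges absolutely because
$w\in L^1\cap L^4$. We are left with $\lambda_j\int\rmd x\,\vartheta x_j^2=0$.
Thus $\lambda=0$.

So $u_a=\nu^{-1}v$ solves \eqref{vort}. It is smooth by elliptic regularity,
and $\|\nabla u_a\|=\|\omega_a\|<\infty$. The field
$(u_a\cdot\nabla)u_a-\nu\Delta u_a-f$ has zero curl, so it is a gradient, and
the first two equations in \eqref{ns} hold. We have already obtained
\eqref{moments}. By \eqref{X} and \eqref{sest},
\[
|v-\sigma x^\perp|\le|\tilde v|+r|s|
\le C\eps^{2/3}|\log\eps|^4\rho^{-2}.
\]
Since $\eps=\nu^2$, this implies \eqref{asym}, and with it the condition at
infinity.

By \eqref{moments} the point $a$ is determined by $u_a$, so the family is
injective. To prove continuity, fix $f$ and $\eps$, and indicate by a subscript
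the dependence on $a$ of the objects written in the coordinates centred at $a$.
The torque does not depend on $a$, so $\sigma_a-\sigma_{a'}$ and $b_a-b_{a'}$
are supported in $B_R$. Hence $\mc L_a-\mc L_{a'}:X\to Y$ tends to zero in norm
as $a'\to a$. By the uniqueness in Theorem \ref{thm:lin},
\[
\mc R_{a'}-\mc R_a=\mc R_a(\mc L_a-\mc L_{a'})\mc R_{a'} ,
\]
so that $\mc R_a$ is continuous in $a$. The function $g_a-\av{g_a}\in Y$ is
continuous in $a$, and $N$ does not depend on $a$. The contraction being
uniform, its fixed point is continuous in $X$. Returning to the original
coordinates, $\omega_a$ is continuous in $L^2$, and $u_a(x)$ is continuous in
$a$ for each $x$. Finally, \eqref{asym} gives
$|u_a-u_{a_0}|\le C(\nu)(1+|x|)^{-2}$ on $\mc V$. By dominated convergence,
$u_a-u_{a_0}$ is continuous in $H^1$.
\qed

\noindent{\bf Proof of Theorem \ref{thm:gen}.} Openness is contained in Lemma
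\ref{lem:inv}. To prove density, fix $a$, and let
$I=(\max\{|a|-R_0,0\},\,|a|+R_0)$. Every circle centred at $a$ with radius in
$I$ meets the disk $\{|x|<R_0\}$.

We first observe that for any $k\in C_c^\infty(I)$ there is $f_k\in\mc F$ with
$\av{(f_k)_\theta}=rk$. Indeed, choose a smooth function $\chi\ge0$, compactly
supported in $\{|x|<R_0\}$, with $\av\chi>0$ on the support of $k$. The field
$k\,\chi\,\av\chi^{-1}(x-a)^\perp$ has the required angular average. Its mean
can be cancelled by adding a field $\chi_1(x)(x-a)$, with a suitable
$\chi_1\in C_c^\infty(\{|x|<R_0\})$, and this does not change the angular
component. By \eqref{b}, the profile $\tau$ associated with $(f_k,a)$ is the
solution of $\tau''+3\tau'/r=-k$ which is bounded and vanishes at infinity. In
particular, every $\tau\in C_c^\infty(I)$ is the profile of some force in
$\mc F$.

Take $k\ge0$, $k\not\equiv0$. By \eqref{sigma}, the corresponding profile
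$\tau$ and torque are strictly positive. Given $f\in\mc F$, the profile of
$f+tf_k$ is $\sigma+t\tau$. By Sard's theorem applied to $\sigma/\tau$, the
pair $(f+tf_k,a)$ is regular for almost every $t$. We may therefore assume that
$(f,a)$ is regular.

The zeros of $\sigma$ then lie in $I$, because $\sigma$ equals $\sigma(0)$ to
the left of $I$ and $M/(4\pi r^2)$ to the right. Choose
$\alpha\in C_c^\infty(I)$ such that
\[
|\alpha|\le\tfrac12,\qquad\alpha(r_j)=0,\qquad
b(r_j)+2\sigma'(r_j)\,\alpha'(r_j)>0\qquad\forall\,j .
\]
Let $\hat f\in\mc F$ have profile $\alpha\sigma$. For $t\in[0,1]$ the pair
$(f+t\hat f,a)$ is regular, with profile $(1+t\alpha)\sigma$, and its
coefficient \eqref{b} is
$b_t=b+t[(\alpha\sigma)''+3(\alpha\sigma)'/r]$. As $1+t\alpha>0$, its Rayleigh
form is
\[
Q_n^t(\phi,\varphi)=\int\!\rmd x\,\nabla\phi\cdot\nabla\bar\varphi
+\Lambda\Big[\frac{b_t}{1+t\alpha}\,\phi\,\bar\varphi\Big],
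\]
where $\Lambda$ refers to the unperturbed $\sigma$. This formula defines an
analytic family of operators on the complex disk $|t|<2$, each equal to the
identity plus a compact operator. Since
$b_1(r_j)=b(r_j)+2\sigma'(r_j)\alpha'(r_j)>0$, Lemma \ref{lem:crit} shows that
$Q_n^1$ is invertible for all $n\ge2$. By the analytic Fredholm theorem,
$Q_n^t$ is invertible for $t$ outside a discrete set. The union of these sets
over $n$ is countable. Hence $(f+t\hat f,a)$ is admissible for arbitrarily
small $t>0$.
\qed

\noindent{\bf Proof of Corollary \ref{cor}.} For i), take the forces such that
$(f,0)$ is admissible. They form an open and dense set by Theorem
\ref{thm:gen}. The map of Theorem \ref{thm:main}, restricted to a closed disk
in $\mc V$, is a homeomorphism onto its image.

For ii), fix $\nu_1<\nu_0$ in Theorem \ref{thm:main}. If $u$ solves \eqref{ns}
with data $(\nu_1,f)$, then $(\nu/\nu_1)u$ solves it with data
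$(\nu,(\nu/\nu_1)^2f)$. So the open set $(\nu/\nu_1)^2\,\mc U$ has the required
property.

For iii), the forces such that $(f,a)$ is admissible for all $a\in\bb Q^2$ form
a residual set. For such a force the set $A_f$ of admissible centres is open
and dense. It suffices to cover $K$ by finitely many of the disks $\mc V$ given
by Theorem \ref{thm:main}.
\qed

\end{document}
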